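\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{proposition}{\bf Proposition}
\newtheorem{definition}{\bf Definition}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{corollary}{\bf Corollary}

\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\HH{{\mathbb H}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\a{\alpha}
\def\e{\varepsilon}
\def\vp{\varphi}
\def\im{{\rm Im}\,}
\def\dist{{\rm dist}}
\def\diam{{\rm diam}\,}
\def\osc{{\rm osc}}
\def\ov{\overline}
\def\proof{\noindent{\bf Proof. }}
\def\proofof#1{\vskip.2cm\noindent{\bf Proof of proposition \ref{#1}. }}
\def\step#1{\vskip.2cm\noindent{\bf Step #1. }}
\def\remark{\vskip.2cm \noindent{\bf Remark. }}
\def\qedprop{\hfill$\blacksquare$\vskip.3cm}
\def\qedlem{\hfill$\square$\vskip.3cm}

\begin{document}

\title{On the Area of Cremer Julia Sets in Arbitrary Degree.}
\author{Claude}
\date{Autonomous unpublished manuscript}
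\maketitle

\begin{abstract}
Let $\a$ be an irrational number whose partial quotients are bounded outside
a set of indices of density zero. The remaining partial quotients are
arbitrary. We prove that if $\a$ is not a Bruno number, then every
polynomial of degree at least $2$ having a cycle of multiplier
$e^{2i\pi\a}$ has a Julia set of positive area. If $\a$ is a Bruno number,
the same holds as soon as the boundaries of the corresponding Siegel disks
contain no critical point. For these rotation numbers, this proves a
conjecture stated by Qiao and Qu in degree $2$, and extends it to all degrees.
\end{abstract}

\section{Introduction.}

Let $f$ be a polynomial of degree at least $2$ with a cycle of multiplier
$e^{2i\pi\a}$, where $\a=[a_0,a_1,a_2,\ldots]$ is irrational. Let $p_n/q_n$
be the approximants to $\a$ (see appendix~\ref{app}). Either the cycle is
linearizable, and it is the center of a cycle of Siegel disks, or it is a
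{\em Cremer cycle}.

Which case occurs depends only on the Bruno sum
$$B(\a)=\sum_{n\geq0}\frac{\log q_{n+1}}{q_n}.$$
Bruno \cite{br} showed that $B(\a)<\infty$ implies linearizability. For
quadratic polynomials, Yoccoz \cite{y} proved the converse, and Buff and
Ch\'eritat \cite{bc1} completed the proof that the Siegel disk of
$e^{2i\pi\a}z+z^2$ has conformal radius comparable to $e^{-B(\a)}$. The
converse is now known in all degrees, by work of Dudko, Luo and Zhang
\cite{dlz} combined with a reduction due to Buff, Ch\'eritat and Roesch
\cite{bcr}, and independently by work of Geyer \cite{g}.

One would like to know what is left when the Siegel disk has disappeared.
Following a program of Douady, Buff and Ch\'eritat \cite{bc2} constructed
quadratic polynomials with a Cremer point and a Julia set of positive area.
They also gave Siegel examples and infinitely renormalizable ones. Further
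examples of the last kind are in \cite{al} and \cite{dl1}. Recently, Qiao and
Qu \cite{qq} found arithmetic conditions under which the Julia set of
$e^{2i\pi\a}z+z^2$ has positive area. They state the conjecture that the area
is positive for every quadratic polynomial with a Cremer point, or with a
Siegel disk whose boundary avoids the critical point. In higher degree, the
examples we know of are particular maps, obtained from quadratic ones or by
successive perturbations inside a chosen family.

We will show that an explicit condition on the rotation number forces positive
area, whatever the degree, the period and the behaviour of the critical orbits.

\begin{definition}
An irrational number $\a$ is of {\em essentially bounded type} if there is an
integer $M$ such that
$$\frac1N\,\#\{1\leq n\leq N~|~a_n>M\}\underset{N\to\infty}\longrightarrow0.$$
\end{definition}

\begin{theorem}\label{main}
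Assume $\a$ is of essentially bounded type and $f$ is a polynomial of degree at
least $2$ with a cycle of multiplier $e^{2i\pi\a}$. Assume that this cycle is a
Cremer cycle, or that the boundaries of its Siegel disks contain no critical
point. Then the Julia set $J(f)$ has positive area.
\end{theorem}

Together with the optimality of Bruno's condition, this gives a statement
whose only hypothesis is arithmetic.

\begin{corollary}
If $\a$ is of essentially bounded type and $B(\a)=\infty$, then every polynomial
of degree at least $2$ with a cycle of multiplier $e^{2i\pi\a}$ has a Julia set
of positive area.
\end{corollary}

For example, one may take $a_{n+1}=2^{q_n}$ when $n$ is a square and $a_{n+1}=1$
otherwise. One may replace the values $2^{q_n}$ by any larger ones, and the
squares by any infinite set of density zero.

The proof does not build $f$ by successive perturbations, and does not use the
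near-parabolic renormalization of Inou and Shishikura on which \cite{bc2}
relies. We fix $f$, and we count how often a typical orbit visits each scale
near an invariant continuum. The deep results we quote are a theorem of
G.~Zhang \cite{z} and the pseudo-Siegel bounds of \cite{dlz}, which extend those
of Dudko and Lyubich \cite{dl2}. Both are stated in section~\ref{sect3}. The idea
that an orbit trying to escape is likely to be recaptured comes from McMullen
\cite{mcm} and from \cite{bc2}. The comparison between landing and escaping
probabilities is in the spirit of Avila and Lyubich \cite{al}.

\remark We do not settle the conjecture for all rotation numbers. Each large
partial quotient costs a bounded factor in our estimate, and we need long runs
of bounded partial quotients to make up for it.

\section{Sketch of the proof.}

Passing to an iterate and translating, we may assume that $f(0)=0$ and
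$f'(0)=e^{2i\pi\a}$. We denote by $\Delta$ the Siegel disk at $0$, with
$\Delta=\emptyset$ in the Cremer case. Except in section~\ref{sect3}, the letters
$c$ and $C$ denote positive constants which depend only on $f$ and $M$, and
$u\asymp v$ means $cv\leq u\leq Cv$. The words ``bounded'' and ``uniformly'' refer
to such constants. We set $\ell_n=|q_n\a-p_n|$.

\step1
A number is {\em noble} if its partial quotients are eventually equal to $1$.
The bounds in \cite{dlz} concern polynomials whose critical points all lie on
the boundary of the Siegel disk. In section~\ref{sect3} we remove this
restriction by means of a maximum principle.

\begin{proposition}\label{extension}
For each $d$ there is a $K$ with the following property. If a polynomial $P$
with $2\leq\deg P\leq d$ has a fixed Siegel disk $\Delta(P)$ with noble rotation
number, then the restriction of $P$ to $\ov{\Delta(P)}$ extends to a
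$K$-quasiconformal homeomorphism of $\C$.
\end{proposition}

Passing to a limit in section~\ref{sect4}, we obtain a hedgehog for $f$.

\begin{proposition}\label{hedgehog}
There is a full continuum $H$ which contains $0$, $\Delta$ and a critical point
of $f$, and a quasiconformal homeomorphism $F$ of $\C$, such that $F=f$ on $H$
and $F(H)=H$.
\end{proposition}

\step2
Let $\HH$ be the upper half-plane and $\psi:\HH/\Z\to\C\setminus H$ a conformal
isomorphism. We equip $\C\setminus H$ with its hyperbolic metric, and we set
$$U_\delta=H\cup\psi\big(\{0<\im\zeta<\delta\}\big).$$
The map $\psi^{-1}\circ F\circ\psi$ induces a quasisymmetric homeomorphism $h$ of
$\R/\Z$. This is the construction of P\'erez-Marco \cite{pm}, except that here
$h$ is not analytic. We will see that it has a finite non-empty set $S$ of
singular points, and that its rotation number is $-\a$. The sign plays no role,
and we write $\a$ for this rotation number too. Maps and subsets of $\R/\Z$ are
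identified with their lifts to $\R$.

\begin{proposition}[\sc Real bounds]\label{real}
There is an increasing homeomorphism $\vp$ of $\R/\Z$ such that
$h(\vp(\theta))=\vp(\theta+\a)$. The intervals
$T_n(\theta)=\vp[\theta,\theta+2\ell_n]$ satisfy
\begin{itemize}
\item[(i)] $|T_n(\theta)|\asymp|T_n(\theta')|$ when $|\theta-\theta'|\leq2\ell_n$,
\item[(ii)] $|T_{n+1}(\theta)|\asymp|T_n(\theta)|$ when $\vp(\theta)\in S$.
\end{itemize}
\end{proposition}

Since $f$ may have critical values outside $H$, it need not expand the
hyperbolic metric. The following substitute is enough.

\begin{proposition}\label{nocontraction}
If $\delta_0$ is small enough and $z,f(z),\ldots,f^k(z)$ all belong to
$U_{\delta_0}\setminus H$, then $\|Df^k(z)\|\geq1/2$ for the hyperbolic metric.
\end{proposition}

These two propositions are proved in sections \ref{sect5} and \ref{sect6}.

\step3
We then describe the scales at which the partial quotients are bounded.

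\begin{definition}
An interval of integers $[n,m]$ is {\em tame} if $a_i\leq M$ for
$n+2\leq i\leq m+1$.
\end{definition}

\begin{proposition}\label{chart}
Assume $[n,m]$ is tame, and $n$ and $m-n$ are large enough. There are a number
$\tau\asymp\ell_m$ and a homeomorphism $\chi:\C/\Z\to\C^*$ such that
\begin{itemize}
\item[(i)] $\chi$ is uniformly quasiconformal on $\{\im\zeta<\ell_n\}$,
\item[(ii)] the Jordan domain $D_t=\chi(\{\im\zeta<t\})\cup\{0\}$ contains $H$
when $t\geq\tau$,
\item[(iii)] for $\tau\leq t\leq\ell_n$, the point $\chi(\theta+it)$ is at bounded
hyperbolic distance from $\psi\big(\vp(\theta)+i|\vp[\theta,\theta+t]|\big)$, and
at $\theta+it$ the map $\chi$ distorts the hyperbolic metrics of $\HH$ and
$\C\setminus H$ by a bounded factor.
\end{itemize}
\end{proposition}

So, although $H$ may have empty interior, its neighborhood $D_\tau$ looks like a
half-plane at all the scales of the tame interval. This has two dynamical
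consequences. An orbit can fall to the bottom in a single step, and it needs a
long time to climb back.

\begin{proposition}\label{trap}
There are constants $R$ and $\Gamma$ such that, in the same situation, for
$\Gamma\ell_m\leq t\leq\ell_n/\Gamma$,
\begin{itemize}
\item[(i)] there is a set $Y_t\subset D_{2t}\setminus D_{t/2}$ of hyperbolic area
at least $c$ such that $f(Y_t)\subset D_\tau$,
\item[(ii)] $f^j(D_t)\subset D_{Rt}$ for $0\leq j\leq c/t$.
\end{itemize}
\end{proposition}

The construction of $\chi$ also yields the next statement. The three proofs are
in section~\ref{sect7}.

\begin{proposition}\label{noperiodic}
The only periodic point in $H$ is $0$.
\end{proposition}

\step4
Let $X$ be the set of points whose orbit never leaves $\ov{U_{\delta_0}}$.

\begin{proposition}\label{injulia}
If $\delta_0$ is small enough, then $X\setminus\Delta\subset J(f)$.
\end{proposition}

\proof
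There are finitely many non-repelling cycles. By proposition~\ref{noperiodic},
we may assume that $0$ is the only non-repelling periodic point in the closed
Jordan domain $\ov{U_{\delta_0}}$. Let $z\in X$ be a Fatou point. It is not in an
attracting or parabolic basin. By Sullivan's theorem, its orbit is therefore
dense in an invariant curve of a Siegel disk. This curve lies in
$\ov{U_{\delta_0}}$, hence so does the center, and the disk is $\Delta$.

It remains to see that $f^{-1}(\Delta)\cap\ov{U_{\delta_0}}=\Delta$ for small
$\delta_0$. Otherwise, there are sequences $z_k\notin\Delta$ and $z'_k\in\Delta$
with $f(z_k)=f(z'_k)$, converging to points of $H$. Since $f$ is injective on
$H$, the two limits coincide. This limit is a critical point in $\ov\Delta$,
contrary to our assumption.
\qedprop

Fix $\delta_0$ so small that propositions \ref{nocontraction} and \ref{injulia}
hold and $\ov{U_{\delta_0}}\setminus H$ contains no critical point. Set
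$\delta=e^{-15}\delta_0$ and $U=U_\delta$. We will prove that $X\setminus\Delta$ has
positive area. {\em Assume by contradiction that it has area zero.} Then the
first time $N(z)$ at which the orbit of $z$ leaves $U$ is finite for almost every
$z\in U\setminus H$.

Given $\gamma\in\,]0,1[$, define a finite measure $\nu$ on $U\setminus H$ and a
number $\e$ by
$$\nu(E)=\int_{U\setminus H}\ \sum_{0\leq k<N(z)}\gamma^k\,{\bf 1}_E(f^k(z))\,dx\,dy,
\qquad \e=\int_{U\setminus H}\big(1-\gamma^{N(z)}\big)\,dx\,dy.$$
By our assumption, $\e\to0$ as $\gamma\to1$. Let $\omega$ be the density of $\nu$
with respect to the hyperbolic area (it is given by an explicit sum in
section~\ref{sect8}). The constants below do not depend on $\gamma$.

\begin{proposition}\label{harnack}
If $z,z'\in U\setminus H$ are at hyperbolic distance at most $1$, then
$\omega(z)\leq C\omega(z')$.
\end{proposition}

Fix $s_0=\vp(\theta_0)\in S$ and set, for $n$ large,
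$$A_n=\omega\circ\psi\big(s_0+i|T_n(\theta_0)|\big).$$
Propositions \ref{real}(ii) and \ref{harnack} give a constant $c_0\in\,]0,1[$ such
that
\begin{equation}\label{loss}
A_{n+1}\geq c_0A_n,
\end{equation}
however large the partial quotients are. Along tame intervals, $A_n$ grows.

\begin{proposition}[\sc Key inequality]\label{key}
There are integers $L$ and $n_0$ and a constant $C_0$ such that if $n\geq n_0$ and
$[n,n+L]$ is tame, then
$$A_{n+L}\geq3A_n-C_0\e.$$
\end{proposition}

Propositions \ref{harnack} and \ref{key} are proved in section~\ref{sect8}.

\step5
Set $n_k=n_0+kL$, and let $w_k$ be the number of $i<k$ such that $[n_i,n_{i+1}]$
is not tame. Since $\a$ is of essentially bounded type, $w_k/k\to0$. Since $\nu$
dominates the Lebesgue measure, $A_{n_0}\geq b_0$ for some $b_0>0$ independent of
$\gamma$. The sequence
$$b_k=b_0\,2^{k-w_k}c_0^{Lw_k}$$
tends to $+\infty$, so its infimum is positive. Choose $\gamma$ so close to $1$
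that $C_0\e\leq\inf b_k$. By induction, (\ref{loss}) and proposition~\ref{key} give
$A_{n_k}\geq b_k$ for all $k$. On the other hand, proposition~\ref{harnack} implies
$$A_n\leq C\,\nu(U\setminus H)<\infty$$
for all $n\geq n_0$. This contradiction proves theorem~\ref{main}.

\section{A maximum principle.\label{sect3}}

In this section we fix $d\geq3$, and $\a$ denotes a noble number. Let $\mathcal P
\simeq\C^{d-1}$ be the space of polynomials $P(z)=e^{2i\pi\a}z+O(z^2)$ of degree at
most $d$. Let $r(P)$ be the conformal radius of $\Delta(P)$, and
$\phi_P:B(0,r(P))\to\Delta(P)$ the linearizing map with $\phi_P'(0)=1$. For the
rotation $R_\a\in\mathcal P$, we have $r=\infty$. We use the following two
results.

\begin{theorem}[G.~Zhang \cite{z}]\label{zhang}
For $P\in\mathcal P\setminus\{R_\a\}$, the boundary of $\Delta(P)$ is a
$K(d,\a)$-quasicircle which contains a critical point.
\end{theorem}

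\begin{theorem}[Dudko, Luo and Zhang \cite{dlz}]\label{dlzthm}
There is a constant $K(d)$, independent of $\a$, with the following property. If
$P\in\mathcal P$ has degree $d$ and all its critical points lie on
$\partial\Delta(P)$, then $\Delta(P)$ is contained in an open $K(d)$-quasidisk
$Z\subset\C$ which contains no critical value of $P$.
\end{theorem}

\remark Here $Z$ is the interior of the pseudo-Siegel disk $\widehat Z^{-1}$ of
\cite[Theorem A]{dlz}, obtained from $\ov{\Delta(P)}$ by filling in parabolic
fjords. The clause on critical values is not displayed in that statement; it is
a feature of the construction (see also \cite{dl2}). A fjord of level $m$ is
attached along an arc which is many steps of $P^{q_{m+1}}$ away from the critical
points of $P^{q_{m+1}}$ on $\partial\Delta(P)$. Each critical value of $P$ is just
one step away from such a point, so it stays on $\partial Z$.
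\vskip.2cm

By Siegel's theorem, $r$ is locally bounded from below. If $P_k\to P\neq R_\a$,
then by theorem~\ref{zhang} the maps $w\mapsto\phi_{P_k}(r(P_k)w)$ have uniformly
quasiconformal extensions to the sphere. Any limit linearizes $P$ on $\D$ and
sends some point of $\partial\D$ to a critical point, so it parametrizes the whole
of $\Delta(P)$. Hence $r(P)$ and $w\mapsto\phi_P(r(P)w)$ depend continuously on
$P$, the latter uniformly on $\ov\D$.

Set $P^{[s]}(z)=P(sz)/s$, so that $r(P^{[s]})=r(P)/s$. In particular
$r(P)\to\infty$ as $P\to R_\a$. The set
$$\mathcal M=\{P\in\mathcal P~|~r(P)\geq1\}$$
is compact, since its elements have no critical point in $B(0,1/4)$. On the open
set $\{r>1\}$, the restriction of $\phi_P$ to $\ov\D$ depends holomorphically on
$P$. Let $\mathcal Z$ be the set of $P$ of degree $d$ with $r(P)=1$ and all critical
points on $\partial\Delta(P)$.

The main theorem of \cite{bcr} locates the maximum of the conformal radius. The
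next lemma does the same for arbitrary plurisubharmonic functions, by a
different argument.

\begin{lemma}\label{maxprinciple}
If $\Phi:\mathcal M\to\R$ is continuous, and plurisubharmonic on $\{r>1\}$, then
$\max_{\mathcal M}\Phi=\sup_{\mathcal Z}\Phi$.
\end{lemma}

\proof
Let $\kappa>0$ and let $P_0$ maximize $\Phi+\kappa\|P\|^2$ on $\mathcal M$. It is
enough to show that $P_0\in\mathcal Z$. The function
$\Phi_1=\Phi+\kappa\|P\|^2-\kappa\|P-P_0\|^2$ is plurisubharmonic on $\{r>1\}$, and
attains its maximum on $\mathcal M$ only at $P_0$. So $r(P_0)=1$.

Assume that $P_0\notin\mathcal Z$. Then $\partial\Delta(P_0)$ contains $k\leq d-2$
critical points, counted with multiplicity. For $P$ in a small closed ball
$\mathcal B$ centered at $P_0$, let $c_1(P),\ldots,c_k(P)$ be the critical points close
to these. No other critical point lies on $\partial\Delta(P)$, so at least one of
them does. Set $E_N(P,z)=\prod_{0\leq j<N}P^j(z)$. The mean of $\log|\phi_P|$ on
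the circle of radius $r(P)$ is $\log r(P)$. By unique ergodicity of the rotation,
there are positive numbers $\e_N\to0$ with
$$\Big|\frac1N\log|E_N(P,z)|-\log r(P)\Big|\leq\e_N
\quad\text{for }P\in\mathcal B,\ z\in\partial\Delta(P).$$
Let $V_N$ be the set of $P\in\mathcal B$ for which the elementary symmetric functions
of the numbers $E_N(P,c_i(P))$ take the same values as at $P_0$. On $V_N$ we
have $|\log r|\leq2\e_N$. Moreover $V_N$ is defined by $k<d-1$ holomorphic
equations, so it has positive dimension at each point. With $s=e^{-3\e_N}$, the
function $P\mapsto\Phi_1(P^{[s]})$ is plurisubharmonic near $V_N$. By the maximum
principle on analytic sets, there is a $P_N\in V_N\cap\partial\mathcal B$ with
$\Phi_1(P_N^{[s]})\geq\Phi_1(P_0^{[s]})$. A limit value of $(P_N)$ is a second
point of $\mathcal M$ where $\Phi_1$ is maximal, which is a contradiction.
\qedlem

We need a few facts on polynomials $P$ of degree between $1$ and $d$. Set
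$\osc(z,r)=\sup_{B(z,r)}|P-P(z)|$. By Schwarz's lemma, $\osc(z,r)/r$ is
non-decreasing in $r$. Moreover, with $C$ depending only on $d$,
\begin{equation}\label{poly}
\osc(z,2r)\leq C\osc(z,r),\qquad P(B(z,r))\supset B\big(P(z),\osc(z,r)/C\big),
\end{equation}
and $|P-P(z)|\geq\osc(z,r)/C$ somewhere on any continuum joining $z$ to
$\partial B(z,r)$. Indeed, one may normalize to $z=P(z)=0$ and $r=\osc(z,r)=1$,
and such polynomials form a compact family of non-constant maps.

\begin{lemma}\label{zakeri}
For $P\in\mathcal Z$, the restriction of $P$ to $\ov{\Delta(P)}$ extends to a
quasiconformal homeomorphism of the sphere, with dilatation bounded in terms
of $d$.
\end{lemma}

\proof
Let $g$ be the inverse branch of $P$ on $Z$ which fixes $0$. Take $a,b,b'\in Z$
with $|a-b|\leq|a-b'|$. Since $Z$ is a quasidisk, $a$ and $b$ are joined in $Z$ by
a path of diameter at most $C|a-b|$. Considering its image by $g$, we get
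$$\osc\big(g(a),|g(a)-g(b)|\big)\leq C|a-b|\leq C|a-b'|\leq
C\osc\big(g(a),|g(a)-g(b')|\big).$$
Hence $|g(a)-g(b)|\leq C|g(a)-g(b')|$. So $g$ is quasisymmetric
\cite[Theorem 10.19]{hei} and $g(Z)$ is a quasidisk, with constants depending
only on $d$. The conformal map $P:g(Z)\to Z$ extends by quasiconformal reflection.
\qedlem

\proofof{extension}
Let $P_*\in\mathcal P$ be non-linear, rescaled so that $r(P_*)=1$. For
$P\in\mathcal M$, let $\psi_P$ be a conformal map from the exterior of $\D$ to the
exterior of $\phi_P(\D)$ fixing $\infty$, and let $k_P=\psi_P^{-1}\circ\phi_P$ on
$\partial\D$. We must control $h_*=k_{P_*}\circ R_\a\circ k_{P_*}^{-1}$.

Extend $k_P$ to the sphere by the Douady--Earle extension on each side of the
circle. Let $\mu_P$ be the part outside $\D$ of its Beltrami form, and let $\mu$ be
the part inside $\D$ of the Beltrami form of $k_{P_*}$. Mark four points on
$\partial\D$. The Teichm\"uller space of the marked sphere is isomorphic to $\HH$.
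In this space, consider the points
$$\sigma(P)=[\mu+\mu_P]\quad\text{and}\quad\sigma'(P)=[\mu+R_\a^*\mu_P].$$
The forms $\mu_P$ have norm at most a constant less than $1$, which depends on $d$
and $\a$, and they depend continuously on $P$ for pointwise convergence. So
$\sigma$ and $\sigma'$ are continuous on $\mathcal M$.

The form $\mu_P$ is the Beltrami form of a quasiconformal extension of
$\phi_P|_{\D}$. We may use any other extension without changing $\sigma$ or
$\sigma'$, because a homeomorphism which is the identity on $\ov\D$ is isotopic to
the identity relative to $\ov\D$. On $\{r>1\}$, the $\lambda$-lemma of Bers and
Royden locally provides extensions whose Beltrami forms depend holomorphically on
$P$. So $\sigma$ and $\sigma'$ are holomorphic there. Therefore
$$\Phi=\frac{|\sigma-\sigma'|^2}{\im\sigma\;\im\sigma'}$$
is plurisubharmonic on $\{r>1\}$, as its logarithm is. It is an increasing
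function of the Teichm\"uller distance from $\sigma$ to $\sigma'$.

Since $\phi_P\circ R_\a=P\circ\phi_P$, lemma~\ref{zakeri} bounds this distance on
$\mathcal Z$ in terms of $d$. By lemma~\ref{maxprinciple}, the same bound holds at
$P_*$, for every choice of the four points.

Now $\mu+\mu_{P_*}$ is straightened by $k_{P_*}$. Let $G\circ k_{P_*}$ straighten
$\mu+R_\a^*\mu_{P_*}$. Then $G$ is conformal in $\D$, and $G=G_e\circ h_*$ on
$\partial\D$, with $G_e$ conformal outside $\D$. We have shown that $G$ moves the
cross-ratio of any four points of $\partial\D$ by a bounded hyperbolic distance in
$\C\setminus\{0,1\}$. By Ahlfors's criterion, $G(\partial\D)$ is a quasicircle, and
so $h_*=G_e^{-1}\circ G$ is quasi-M\"obius, with constants depending only on $d$.

Finally, $h_*$ is $d$-Lipschitz. Indeed, seen from $\infty$, the harmonic measure
of an arc $I\subset\partial\Delta(P_*)$ in the complement of
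$P_*^{-1}(\ov{\Delta(P_*)})$ is $1/\deg P_*$ times that of $P_*(I)$ in the
complement of $\ov{\Delta(P_*)}$, and the first domain is contained in the second.
So three equidistant points have well separated preimages under $h_*$, and $h_*$
is quasisymmetric with a constant depending only on $d$. Extend it
quasiconformally outside $\D$, fixing $\infty$, conjugate by $\psi_{P_*}$, and glue
with $P_*$ along the quasicircle $\partial\Delta(P_*)$.
\qedprop

\section{The hedgehog and its circle map.\label{sect4}}

We return to the polynomial $f$. We will use Rickman's gluing lemma in the
following form (compare \cite[Lemma 2]{dh}): {\em a homeomorphism which coincides
with a polynomial on a compact set, and is $K$-quasiconformal off this set, is
$K$-quasiconformal.} Indeed, the difference of the two maps is continuous,
vanishes on the compact set, and has square integrable derivatives off this set,
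locally. So it belongs to $W^{1,2}_{\rm loc}$, with derivative zero almost everywhere
on the compact set.

\proofof{hedgehog}
Take noble numbers $\a_j\to\a$ and set $f_j=e^{2i\pi(\a_j-\a)}f$. Let $\Delta_j$ be
the Siegel disk of $f_j$, and $F_j$ the extension given by
proposition~\ref{extension}. Extracting a subsequence, we may assume that
$\ov{\Delta_j}$ converges to a continuum $H_0$. It contains $0$ and a critical point.
The maps $F_j$ fix $0$, and $f$ does not vanish identically on $H_0$. So we may
assume that $F_j$ converges to a quasiconformal homeomorphism $F$. Then $F=f$ on
$H_0$ and $F(H_0)=H_0$.

Let $H$ be the union of $H_0$ and the bounded components $W$ of its complement.
Since $f=F$ on $\partial W$, the argument principle shows that $f$ maps $W$
bijectively to $F(W)$. We replace $F$ by $f$ on these components and apply the
gluing lemma. Finally, $H$ is connected and contains $0$ and a point outside
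$\Delta$. So it meets every invariant curve in $\Delta$, and being closed and
invariant, it contains $\Delta$.
\qedprop

Suitably normalized, the exterior uniformizations $\psi_j$ of $\ov{\Delta_j}$
converge to $\psi$. So the circle maps $h_j$ induced by
$\psi_j^{-1}\circ F_j\circ\psi_j$ converge uniformly to $h$. This gives the rotation
number of $h$.

Let $H^*$ be the component of $f^{-1}(H)$ which contains $H$. Near a critical
point in $H$, the map $f$ is at least two-to-one, whereas it is injective on $H$.
So $f^{-1}(H)\setminus H$ accumulates on $H$. As $f^{-1}(H)$ has finitely many
components,
\begin{equation}\label{bigger}
H^*\neq H.
\end{equation}

Choose $r_0<1/4$ such that $U_{2r_0}\setminus H$ contains no critical value. A
{\em branch} is a holomorphic map $g:\{0<\im\zeta<r_0\}\to\HH$ with
$f\circ\psi\circ g=\psi$. A branch is determined by its value at one point, and it is
injective on each half-disk $B^+(x)=B(x,r_0)\cap\HH$, $x\in\R$.

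In the coordinate $\psi_j$, the critical values of $f_j$ with imaginary part in
$[0,r_0]$ tend, along a subsequence, to a finite subset $S'$ of $\R/\Z$. Above any
compact interval disjoint from $S'$, for $j$ large, $h_j^{-1}$ continues up to height
$r_0$ as an inverse branch of $f_j$. Reflecting and passing to the limit, we see that
on each component of $\R\setminus S'$, the map $h^{-1}$ is the boundary value of a
branch. If the branches on the two sides of a point of $S'$ coincide, this branch
extends univalently across the point, and we remove the point from $S'$. We define
$S=h^{-1}(S')$. Thus, at each $s\in S$, there are two {\em distinct} branches $g_-$
and $g_+$, with boundary values $h^{-1}$ on the left and on the right of $h(s)$.

By reflection, Koebe's theorem and the quasisymmetry of $h$, there is a constant
$c_1>0$ such that
\begin{equation}\label{cone}
\begin{array}{c}
\text{for $x\in\R\setminus S$, $h$ extends univalently to
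$B\big(x,2c_1\min(1,\dist(x,S))\big)$,}\\
\text{and $f\circ\psi=\psi\circ h$ on the upper half of this disk.}
\end{array}
\end{equation}
If $S$ were empty, $f$ would map no point close to $H$ and outside $H$ into $H$,
contrary to (\ref{bigger}). So $S\neq\emptyset$.

\begin{lemma}\label{omit}
Let $s\in S$ and let $\rho>0$ be small. On any half-disk $B^+(x)$, any branch $g$ omits
at least one of the two points $w_\pm=s\pm\rho+ic_1\rho$.
\end{lemma}

\proof
By (\ref{cone}), $w_\pm=g_\pm(\zeta_\pm)$ with $\zeta_\pm\in B^+(h(s))$. If $g$ takes
both values on $B^+(x)$, it does so at points $\zeta_\pm+k_\pm$ with $k_\pm\in\Z$.
Since $4r_0<1$, we have $k_+=k_-$. Then $g_+=g(\cdot+k_+)=g_-$, which is false.
\qedlem

The points of $S$ behave like critical points.

\begin{lemma}\label{power}
There is a $b>1$ such that for $s\in S$ and $0<u\leq v\leq1$,
\begin{equation}\label{powerlaw}
\frac{h(s+u)-h(s)}{h(s+v)-h(s)}\leq C\Big(\frac uv\Big)^b.
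\end{equation}
Moreover, $|h(I)|/|I|\leq C|h(J)|/|J|$ for all intervals $I\subset J$.
\end{lemma}

\proof
We may assume that $v$ is small. Let $V$ be a small disk centered at $h(s)$, slit
along its left radius. By reflection, $g_+$ maps $V$ into
$V'=\C\setminus\,]-\infty,s]$. It omits $w_-$, which is at bounded distance from
$s+\rho$ in $V'$. So at $h(s+\rho)$, it contracts the hyperbolic metrics of $V$ and
$V'$ by a factor $1/b<1$ independent of $\rho$. The length of $[s+u,s+v]$ in $V'$ is
$\frac12\log(v/u)$. The length of $h[s+u,s+v]$ in $V$ is
$\frac12\log\frac{h(s+v)-h(s)}{h(s+u)-h(s)}+O(1)$. This gives (\ref{powerlaw}).

Now let $s$ be a point of $S$ closest to $I$, and set $m(\rho)=(h(s+\rho)-h(s))/\rho$.
By (\ref{cone}), Koebe's theorem and quasisymmetry,
$$\frac{|h(I)|}{|I|}\asymp m\big(\dist(I,S)+|I|\big)\quad\text{and}\quad
\frac{|h(J)|}{|J|}\asymp m\big(\dist(I,S)+|J|\big).$$
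By (\ref{powerlaw}), and since $m\asymp1$ on $[1,\infty[$, we have
$m(\rho)\leq Cm(\rho')$ for $\rho\leq\rho'$.
\qedlem

\section{Real bounds.\label{sect5}}

We adapt the arguments of Herman \cite{her} and \'Swi\c atek \cite{sw} for
critical circle maps. The first lemma is a form of the almost Schwarz inclusion of
de Faria and de Melo \cite{fm}.

\begin{lemma}\label{koebe}
There is an $\e_1>0$ with the following property. Let $T$ be an open interval such
that $h^j(T)\cap S=\emptyset$ for $0\leq j<k$, and $\sum_{j=0}^k|h^j(T)|^2\leq\e_1$.
Then for $i\leq k$, the map $h^{-i}$ extends univalently to the disk with diameter
$h^k(T)$, by a composition of branches. If a point $\zeta$ of the upper half of this
disk sees $h^k(T)$ under the angle $\vartheta$, then $h^{-i}(\zeta)$ sees $h^{k-i}(T)$
under an angle at least $\vartheta-1/10$.
\end{lemma}

\proof
Consider one step, from $I=h^{j+1}(T)$ to $h^j(T)$, with its branch $g$. Translate so
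that $I$ is centered at $0$. The map $\Theta(\zeta)=\zeta/(1+\zeta^2/r_0^2)$ sends
$B^+(0)$ conformally onto $\HH$. If $\zeta$ sees $I$ under an angle at least $\pi/4$,
then $|\zeta|\leq2|I|$. So $\Theta(\zeta)$ sees $\Theta(I)$ under the same angle, up to
an error $O(|I|^2)$. The angle under which an interval is seen is a bounded harmonic
function on $\HH$. By the maximum principle, $g\circ\Theta^{-1}:\HH\to\HH$ does not
decrease it. So the total loss is at most $C\e_1$, and the lemma follows by induction
on $i$.
\qedlem

\begin{lemma}\label{distortion}
Let $J\subset T$ be intervals. Assume that the intervals $h^j(T)$, $0\leq j\leq k$,
cover each point of $\R/\Z$ at most $Q$ times, and that both components of
$h^k(T\setminus J)$ have length at least $|h^k(J)|/Q$. Then, with $C$ depending also
on $Q$,
\begin{itemize}
\item[(a)] both components of $T\setminus J$ have length at least $|J|/C$,
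\item[(b)] $h^k$ is $C$-quasisymmetric on $J$,
\item[(c)] $|h^k(I)|/|h^k(J)|\leq C|I|/|J|$ for every interval $I\subset J$.
\end{itemize}
\end{lemma}

\proof
At most $Q\,\#S$ of the intervals $h^j(T)$ meet $S$, and $\sum|h^j(T)|^2\leq Q^2$. So
$h^k$ is a composition of a bounded number of pieces, each of which is either a single
iterate or an iterate to which lemma~\ref{koebe} applies. For a single iterate, the
three properties follow from quasisymmetry and lemma~\ref{power}. For the other
pieces, they follow from Koebe's distortion theorem. Property (a) allows us to go
through the pieces one after the other, starting with the last.
\qedlem

\proofof{real}
Set $q=q_n$, and denote by $I(x)$ the short arc from $x$ to $h^q(x)$. Choose $x_0$
minimizing $|I(x)|$, and set $I_k=I(h^{-k}(x_0))$. The intervals adjacent to $I_k$ are
$I_{k-q}$ and $I_{k+q}$. For $0\leq k\leq30q_{n+1}$, we apply
lemma~\ref{distortion}(a) to $J=I_k$ and $T=I_{k-q}\cup I_k\cup I_{k+q}$. The overlap is
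bounded by appendix~\ref{app}, and the hypothesis on $h^k(T\setminus J)$ holds by the
choice of $x_0$. We get $|I_k|\leq C|I_{k\pm q}|$. So in this range of indices, adjacent
intervals have comparable lengths.

Any point $x$ lies in some $I_k$ with $10q_{n+1}\leq k\leq12q_{n+1}$. Each of the two arcs
from $x$ to $h^{\pm2q}(x)$ contains a neighbor of $I_k$, and is contained in the union of
three consecutive intervals. So these two arcs have comparable lengths.

This excludes wandering intervals: if $x$ were an endpoint of a maximal one, then as
$n\to\infty$, one of the two arcs would contain it and the other would shrink to a point.
So $\vp$ exists, and (i) follows.

For (ii), write $T_n=T_n(\theta)$ and $k=q_{n+1}$. The map $h^k$ shifts the parameter
$\theta$ by $\pm\ell_{n+1}$. So by (i), $|h^k(T_{n+1})|\asymp|T_{n+1}|$ and
$|h^k(T_n)|\asymp|T_n|$. Also by (i), lemma~\ref{distortion} applies to $h^{k-1}$ and
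$J=h(T_n)$, with $T$ the union of $J$ and its two neighbors of the form $T_n(\theta')$.
Using (\ref{powerlaw}), we get
$$\frac{|T_{n+1}|}{|T_n|}\asymp\frac{|h^k(T_{n+1})|}{|h^k(T_n)|}
\leq C\frac{|h(T_{n+1})|}{|h(T_n)|}\leq C\Big(\frac{|T_{n+1}|}{|T_n|}\Big)^b.$$
Since $b>1$, the ratio is bounded from below.
\qedprop

Note that if $[n,m]$ is tame, then by (i),
\begin{equation}\label{qs}
|\vp[\theta-t,\theta]|\asymp|\vp[\theta,\theta+t]|\quad\text{for all }\theta\text{ and }
2\ell_m\leq t\leq2\ell_n.
\end{equation}

\section{Proof of proposition \ref{nocontraction}.\label{sect6}}

The argument parallels the fact that high iterates of a critical circle map have
negative Schwarzian derivative (see \cite{ef}). Write $f^j(z)=\psi(\zeta_j)$, and set
$$y_j=\im\zeta_j,\qquad\eta_j=y_j/\dist(\zeta_j,S).$$

\step1
We claim that
\begin{equation}\label{onestep}
\log\|Df(f^j(z))\|\geq c\eta_j^2-C(y_j^2+y_{j+1}^2).
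\end{equation}
Consider the branch $g$ with $g(\zeta_{j+1})=\zeta_j$, restricted to
$B^+({\rm Re}\,\zeta_{j+1})$. At $\zeta_{j+1}$, the hyperbolic metric of this half-disk is
$1+O(y_{j+1}^2)$ times that of $\HH$. By Schwarz's lemma, this proves (\ref{onestep}) when
$\rho=\dist(\zeta_j,S)$ is bounded from below. When $\rho$ is small, $g$ omits one of the
points $w_\pm$ of lemma~\ref{omit}, say $w$. The hyperbolic metric of $\HH\setminus\{w\}$
is $\sinh(\mathcal G)/\mathcal G$ times that of $\HH$, where $\mathcal G$ is the Green function
of $\HH$ with pole $w$. Since $\mathcal G(\zeta_j)\geq c\eta_j$, Schwarz's lemma gives
(\ref{onestep}) again.

\step2
We claim that for each $\kappa>0$, there are an $N$ and a $\delta_0$ such that every
orbit of length $2N$ in $U_{\delta_0}\setminus H$ satisfies
\begin{equation}\label{block}
\sum_{0\leq j<N}y_j^2\leq\kappa\max_{0\leq j<2N}\eta_j^2.
\end{equation}
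Take $n$ large and $N=q_{n+1}$. First consider a real point $x=\vp(\theta)$ whose first $2N$
iterates avoid $S$, and let $T=\vp\,]\theta-4\ell_n,\theta+4\ell_n[$. For each $i<N$, there is a
first $k\in[i,i+N[$ such that $h^k(T)$ meets $S$. By lemma~\ref{koebe}, Koebe's theorem and
proposition~\ref{real}(i),
$$\frac{(h^i)'(x)}{|h^i(T)|}\asymp\frac{(h^k)'(x)}{|h^k(T)|}\leq\frac{(h^k)'(x)}{\dist(h^k(x),S)}.$$
The intervals $h^i(T)$ have bounded overlap, and their lengths tend uniformly to $0$ as
$n\to\infty$. So $\sum_{i<N}|h^i(T)|^2\to0$, and we can fix $n$ such that for all such $x$,
$$\sum_{i<N}(h^i)'(x)^2\leq\frac\kappa2\max_{k<2N}\frac{(h^k)'(x)^2}{\dist(h^k(x),S)^2}.$$
Now let $\eta$ be small in terms of $N$. If $\eta_j\leq\eta$ for all $j<2N$, set
$x={\rm Re}\,\zeta_0$. By (\ref{cone}), Koebe's theorem and induction on $j$,
$$\zeta_j=h^j(x)+iy_0(h^j)'(x)\big(1+O(N\eta)\big),$$
and (\ref{block}) follows. Otherwise, (\ref{block}) holds as soon as $N\delta_0^2\leq\kappa\eta^2$.

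\step3
Cut the orbit into blocks of length $N$. By (\ref{block}),
$$\sum_{j\leq k}y_j^2\leq2\kappa\sum_{j<k}\eta_j^2+(2N+1)\delta_0^2.$$
Choose $\kappa$ small in terms of the constants in (\ref{onestep}). Summing (\ref{onestep}), we
get $\log\|Df^k(z)\|\geq-CN\delta_0^2$, which is at least $-\log2$ when $\delta_0$ is small.
\qedprop

\section{Quasiconformal charts.\label{sect7}}

\subsection{Construction of the chart.}

We use the Beurling--Ahlfors extension of a function $k:\R\to\R$,
$$\mathcal Ek(\theta+it)=\frac1{2t}\int_{-t}^tk(\theta+u)\,du
+\frac it\int_0^t\big(k(\theta+u)-k(\theta-u)\big)\,du.$$
It is linear in $k$ and extends a translation by the same translation. If $k$ is an
increasing homeomorphism, $\mathcal Ek$ is a diffeomorphism of $\HH$. If moreover $k$ is
uniformly quasisymmetric on $[\theta-t,\theta+t]$, then at $\theta+it$ the map $\mathcal Ek$
distorts the hyperbolic metric by a bounded factor, and its value is at bounded hyperbolic
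distance from $k(\theta)+i|k[\theta,\theta+t]|$ (see \cite[Chapter IV]{a}).

Let $m$ be large; no tameness is needed yet. Choose $\tau_0\in[2\ell_m,4\ell_m]$ with
$1/\tau_0\in\Z$. Let $\vp_m$ be the piecewise affine map which agrees with $\vp$ on $\tau_0\Z$.
By proposition~\ref{real}(i), its consecutive slopes are comparable. Set
$$\Psi=\mathcal E\vp_m,\qquad\Xi=\psi\circ\Psi,\qquad\tau=C_1\tau_0,\qquad
D=H\cup\Xi(\{0<\im\zeta<\tau\}),$$
where $C_1$ is a large constant, fixed in the next proof. The map $\Xi$ is uniformly
quasiconformal on $\{0<\im\zeta<\tau\}$.

\begin{lemma}\label{rotations}
Let $\beta\in\R/\Z$ and $0\leq j\leq q_{m+1}$ satisfy $\dist(j\a,\beta)\leq2\ell_m$. There is a
uniformly quasiconformal homeomorphism $F_\beta$ of $\ov D$ such that $F_\beta=f^j$ on $H$ and
$$F_\beta\big(\Xi(\theta+i\tau)\big)=\Xi(\theta+\beta+i\tau).$$
\end{lemma}

\proof
Set $k=\vp_m^{-1}\circ h^j\circ\vp_m$. It is within $3\tau_0$ of the translation by $\beta$. By
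lemma~\ref{distortion}(b) and proposition~\ref{real}(i), it is uniformly quasisymmetric on
intervals of length $20\tau_0$. Together, these two facts show that it is uniformly
quasisymmetric on $\R$. So $\mathcal Ek$ is uniformly quasiconformal.

By linearity, the difference between $\mathcal Ek$ and the translation is $O(\tau_0)$, and its
derivative at height $t$ is $O(\tau_0/t)$. If $C_1$ is large, we can cut off this difference
between the heights $\tau/2$ and $\tau$. We obtain a uniformly quasiconformal homeomorphism $E$
of $\HH/\Z$, with boundary values $k$, equal to the translation above the height $\tau$.

Define $F_\beta=\Xi\circ E\circ\Xi^{-1}$ outside $H$, and $F_\beta=f^j$ on $H$. In the coordinate
$\psi$, the maps $F_\beta$ and $F^j$ are quasiconformal and have the same boundary values. So they
are at finite hyperbolic distance from each other, and $F_\beta$ is continuous at the points of
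$H$. It is thus a homeomorphism. On $D\setminus H$ its dilatation is bounded, and the gluing
lemma applies.
\qedlem

Let $\xi:\{\im\zeta<\tau\}/\Z\to D\setminus\{0\}$ be a conformal isomorphism. Define the welding
homeomorphism $w$ by $\xi(w(\theta)+i\tau)=\Xi(\theta+i\tau)$.

\begin{lemma}\label{welding}
The map $w$ is uniformly quasisymmetric.
\end{lemma}

\proof
For every $\beta$ there is a $j$ as in lemma~\ref{rotations}. So the maps
$x\mapsto w(w^{-1}(x)+\beta)$, which are the boundary values of $\xi^{-1}\circ F_\beta\circ\xi$, are
uniformly quasisymmetric. Fix $t>0$. The periodic function $w(\theta+t)-2w(\theta)+w(\theta-t)$
has mean zero, so it vanishes at some $\theta_*$. Apply the map with $\beta=\theta-\theta_*$ to the
three equidistant points $w(\theta_*-t)$, $w(\theta_*)$, $w(\theta_*+t)$. We get
$w(\theta+t)-w(\theta)\asymp w(\theta)-w(\theta-t)$.
\qedlem

\proofof{chart}
Set $\chi=\Xi$ above the height $\tau$. Below, let $\chi$ be the composition of $\xi$ with a
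uniformly quasiconformal extension of $w$. Then $D_\tau=D$. If $[n,m]$ is tame, (\ref{qs}) shows
that $\vp_m$ is uniformly quasisymmetric on intervals of length $2\ell_n$, and that
$|\vp_m[\theta,\theta+t]|\asymp|\vp[\theta,\theta+t]|$ for $\tau\leq t\leq\ell_n$. The proposition
follows from the properties of $\mathcal E$.
\qedprop

\proofof{noperiodic}
Assume that $p\in H\setminus\{0\}$ is periodic. Choose a multiple $j$ of its period such that
$\beta=j\a$ lies in $[1/3,2/3]$ modulo $1$. For $m$ large, conjugate $F_\beta$ by a Riemann map
$(\D,0)\to(D,0)$. We get a uniformly quasiconformal map of $\D$ which fixes $0$ and the point
$p_m$ corresponding to $p$. By lemma~\ref{welding}, it moves every point of $\partial\D$ by a
distance at least $c$. Such maps are equicontinuous on $\ov\D$, so $|p_m|\leq1-c$.

As $m\to\infty$, the domains $D$ shrink to $H$. A limit of the Riemann maps sends $\D$ to a
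connected open subset of $H$ containing $0$ and $p$. So $0$ and $p$ belong to the same Fatou
component. This is a Siegel disk centered at $0$, and it contains no other periodic point.
\qedprop

\subsection{Proof of proposition \ref{trap}.}

Since $\chi$ is uniformly quasiconformal on $B(\theta,\ell_n)$, it is uniformly quasisymmetric on
$B(\theta,\ell_n/2)$, for each $\theta\in\R$ \cite[Theorem 11.14]{hei}. The same holds for $\Psi$,
extended by reflection. Set $\mathcal D(\theta,t)=\chi(B(\theta,t))$.

\begin{lemma}\label{step}
There is a constant $C_2$ such that if $t/\ell_m$ and $\ell_n/t$ are large enough, then
$$f(\mathcal D(\theta,t))\subset\mathcal D(\theta+\a,C_2t)\quad\text{and}\quad
\diam f(\mathcal D(\theta,t))\asymp\diam\mathcal D(\theta+\a,t).$$
\end{lemma}

\proof
There is a $\theta'$ within $t/2$ of $\theta$ at distance at least $ct$ from $\vp^{-1}(S)$. By
(\ref{cone}) and (\ref{qs}), $h$ extends univalently to the disk of radius
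$c|\vp[\theta,\theta+t]|$ centered at $\vp(\theta')$. By Koebe's theorem and (\ref{qs}), there is
therefore a disk $B_0\subset B(\theta,t)$, with radius and height comparable to $t$, whose image by
$\chi^{-1}\circ f\circ\chi$ has diameter comparable to $t$ and lies in $B(\theta+\a,Ct)$. By
quasisymmetry, $\chi(B_0)$ contains a round disk of radius comparable to
$\diam\mathcal D(\theta,t)$. So by (\ref{poly}),
$$\diam f(\mathcal D(\theta,t))\asymp\diam f(\chi(B_0))\asymp\diam\mathcal D(\theta+\a,t).$$
The inclusion follows from the quasisymmetry of $\chi$ near $\theta+\a$.
\qedlem

We choose $\Gamma$ last, so large that lemma~\ref{step}, estimate (\ref{qs}) and lemma~\ref{spacing}
apply to all the multiples of $t$ that occur below and in section~\ref{sect8}.

\vskip.2cm\noindent{\bf Proof of (i).}
For $n$ large, $D_t$ is close to $H$. By (\ref{bigger}), the connected set $H^*$ meets
$\partial D_t$, at a point $z=\chi(\theta+it)$. The set $\chi(B(\theta+it,t/2))$ contains a disk
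$B(z,r)$ with $r\asymp\diam\mathcal D(\theta,t)$, on which the density of the hyperbolic metric is
comparable to $1/r$. Set $r'=\diam\mathcal D(\theta+\a,t)$. By lemma~\ref{step} and (\ref{poly}), we
have $|f'|\leq Cr'/r$ on $B(z,r)$, and $f(B(z,r))\supset B(f(z),cr')$.

Since $f(z)\in H$, we have $f(z)=\chi(\zeta)$ with $\im\zeta<\tau$ and $|\zeta-\theta-\a|\leq2C_2t$. By
quasisymmetry, if $c'$ is a small constant, the set $\chi(B(\zeta-ic't,c't))$ is contained in
$B(f(z),cr')\cap D_\tau$ and has area at least $c\,r'^2$. Its preimage $Y_t$ in $B(z,r)$ has area at
least $c\,r^2$.

\vskip.2cm\noindent{\bf Proof of (ii).}
By lemma~\ref{step}, $f(\partial D_t)\subset D_{2C_2t}$. As $f$ is a polynomial,
$f(D_t)\subset D_{2C_2t}$. Starting from the last visit to $D_t$, it is enough to consider an orbit
with $z_0\in D_t$ and $z_1,\ldots,z_k\notin D_t$, where $k\leq c/t$. Write $z_j=\chi(\zeta_j)$, and set
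$$\theta_j={\rm Re}\,\zeta_1+(j-1)\a,\qquad r_j=|\zeta_j-\theta_j|/t,$$
distances being measured in $\C/\Z$. We have $r_1<2C_2$. We bound $r_j$ by means of two rules,
valid for bounded $r\geq1$.

First, if $r_j<r$ then $r_{j+1}<C_2r$, by lemma~\ref{step}.

Second, there are constants $C_3$ and $C_4$ with the following property. Assume that $r_i<r$, that
the intervals $]\theta_j-C_3rt,\theta_j+C_3rt[$ are disjoint for $i\leq j\leq i'$, and that they avoid
$\vp^{-1}(S)$ for $i\leq j<i'$. Then $r_{i'}<C_4r$. Indeed, let $T$ be the image by $\vp$ of the first
interval. Lemma~\ref{koebe} applies when $n$ is large. By Koebe's theorem and (\ref{qs}), the image by
$h^{i-i'}$ of the disk with diameter $h^{i'-i}(T)$ contains $B(\vp(\theta_i),c|T|)$, with $c$ independent
of $C_3$. On the other hand,
$$|\Psi(\zeta_i)-\vp(\theta_i)|\leq C|\vp[\theta_i,\theta_i+rt]|,$$
which by (\ref{qs}) is less than $c|T|$ if $C_3$ is large. So $\Psi(\zeta_{i'})$ lies in the disk with
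diameter $h^{i'-i}(T)$, and the quasisymmetry of $\Psi$ gives $r_{i'}<C_4r$.

We may assume that $C_2,C_4\geq1$. Set $R=2C_2(C_2C_4)^{\#S+1}$. Call $j$ singular if $\theta_j$ is within
$C_3Rt$ of $\vp^{-1}(S)$. By lemma~\ref{spacing}, if the constant $c$ in the statement is small, the points
$\theta_1,\ldots,\theta_k$ are $3C_3Rt$-separated. So there are at most $\#S$ singular times. We apply the
first rule at these times and the second one in between. We get $r_j<R$ for all $j\leq k$, hence
$z_j\in D_{Rt}$.
\qedprop

\section{Counting visits.\label{sect8}}

For $\delta'\leq\delta_0$ and $w\in U_{\delta'}\setminus H$, set
$$u_{\delta'}(w)=\sum\gamma^k|(f^k)'(z)|^{-2},$$
where the sum is over all the orbits $z,f(z),\ldots,f^k(z)=w$ contained in $U_{\delta'}$, with $k\geq0$. By
the change of variables formula, $u_\delta$ is the density of $\nu$ with respect to the Lebesgue measure. The
function $\omega$ is $u_\delta$ divided by the density of the hyperbolic area. The latter varies by a bounded
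factor on hyperbolic balls of radius $1$ close to $H$.

\proofof{harnack}
Set $\delta_1=e^5\delta$ and $\delta_2=e^{10}\delta$. Consider an orbit in $U_{\delta'}\setminus H$ ending at
$w$, with $\delta'\leq\delta_1$. The hyperbolic ball of radius $2$ centered at $w$ can be pulled back
univalently along this orbit, and each pull-back lies in the ball of radius $4$ about the corresponding
point. Indeed, if this is true at some stage, then the next pull-back is given by a branch. By
(\ref{onestep}), it lies in a ball of radius $5$, hence in $U_{\delta_0}$. Then
proposition~\ref{nocontraction} brings the radius back to $4$. By Koebe's theorem, if $w$ and $w'$ are at
distance at most $1$,
\begin{equation}\label{shift}
u_{\delta'}(w)\leq Cu_{e^5\delta'}(w').
\end{equation}
So it is enough to prove that $u_{\delta_1}\leq Cu_\delta$ on $U\setminus H$.

The Fatou set is dense. By proposition~\ref{injulia} and compactness, there are finitely many small disks
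$B\subset U_{\delta_2}\setminus H$ and an integer $k_0$ with the following properties. All the points of these
disks leave $\ov{U_{\delta_0}}$ within $k_0$ steps. Each point of $U_{\delta_1}\setminus U$ is within distance $1$
of all the points of one of these disks. An orbit visits $B$ at most $k_0$ times before it leaves
$U_{\delta_2}$. So the integral of $u_{\delta_2}$ over $B$ is at most $k_0\,{\rm area}(U_{\delta_2})$. By
(\ref{shift}), $u_{\delta_1}\leq C$ on $U_{\delta_1}\setminus U$.

Now let $w\in U\setminus H$. In the sum defining $u_{\delta_1}(w)$, cut each orbit after its last point outside
$U$, if there is one. What remains is an orbit $z,\ldots,w$ contained in $U$. Its weight in $u_{\delta_1}(w)$ is
its weight in $u_\delta(w)$, multiplied by
$$1+\gamma\sum_{z'\in U_{\delta_1}\setminus U,\ f(z')=z}u_{\delta_1}(z')\,|f'(z')|^{-2}.$$
This factor is bounded, since $\ov{U_{\delta_1}}\setminus U$ contains no critical point.
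\qedprop

The measure $\nu$ has the following interpretation. Choose $z$ in $U\setminus H$ according to the Lebesgue
measure, and an independent random integer $\Lambda\geq0$ with ${\rm Prob}(\Lambda\geq k)=\gamma^k$. The
{\em trajectory} consists of the points $f^k(z)$ with $k\leq\Lambda$ and $k<N(z)$. Say that it is
{\em interrupted} if $\Lambda<N(z)$. Then $\nu(E)$ is the integral of the number of visits to $E$, and $\e$ is the
measure of the set of interrupted trajectories.

Assume that $[n,m]$ is tame, with $n$ and $L=m-n$ large, and set
$$A(t)=\omega\big(\chi(\theta_0+it)\big).$$

\begin{lemma}\label{spread}
For $\Gamma\ell_m\leq t\leq\ell_n/\Gamma$ and all $\theta,\theta'$, we have
$$\omega\big(\chi(\theta+it)\big)\leq C\omega\big(\chi(\theta'+it)\big)+C\e.$$
\end{lemma}

\proof
By lemma~\ref{spacing}, there is a $k\leq C/t$ such that $\theta+k\a$ is within $t$ of $\theta'$. By the same
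lemma, $[\theta-t,\theta+t]$ contains a bounded number of points of $\bigcup_{j\leq k}(\vp^{-1}(S)-j\a)$, and
it contains an interval of length $ct$ whose translates by $j\a$, $0\leq j\leq k$, are disjoint and avoid
$\vp^{-1}(S)$. Let $T$ be its image by $\vp$. Lemma~\ref{koebe} applies to $T$.

Let $B$ be the disk of radius $|h^k(T)|/16$ centered at height $|h^k(T)|/8$ above the midpoint of $h^k(T)$.
Its points see $h^k(T)$ under an angle greater than $2$. So $h^{-j}(B)$ lies in the disk with diameter
$h^{k-j}(T)$, and these sets are disjoint. By Koebe's theorem, (\ref{qs}) and proposition~\ref{chart}(iii), the
sets $W=\psi(h^{-k}(B))$ and $W'=\psi(B)$ have hyperbolic area comparable to $1$. They lie within bounded
distance of $\chi(\theta+it)$ and $\chi(\theta'+it)$ respectively.

Each visit to $W$ is followed, $k$ steps later, by a visit to $W'$, unless the trajectory is interrupted in
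between. Since the sets $f^j(W)$, $0\leq j\leq k$, are disjoint, this exception occurs at most once in a
trajectory. So $\nu(W)\leq\nu(W')+\e$. We conclude with proposition~\ref{harnack}.
\qedlem

\proofof{key}
Set $t_i=4^{-i}\ell_n/\Gamma$, and let $I$ be the last index with $t_I\geq\Gamma\ell_m$. Since
$\ell_{j+2}\leq\ell_j/2$, we have $L/4-C\leq I\leq CL$. Fix an integer $i_0$ with $4^{i_0}\geq2R$. Given
$i\leq I$, set
$$Y=\bigcup_{0\leq j\leq i-i_0}Y_{t_j}\quad\text{and}\quad\mathcal A=D_{Rt_i}\setminus D_{t_i}.$$
The sets $Y_{t_j}$ are disjoint and lie outside $D_{Rt_i}$.

After a visit to $Y$, the next point of the orbit is in $D_\tau\subset D_{t_i}$. Almost every orbit leaves $U$.
So it has to leave $D_{Rt_i}$, and it cannot visit $Y$ again before doing so. By proposition~\ref{trap}(ii), it
spends at least $c/t_i$ steps in $\mathcal A$ in the meantime. These steps belong to the trajectory, except
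possibly after the last visit to $Y$ of an interrupted trajectory. Therefore
\begin{equation}\label{flux}
\nu(Y)\leq Ct_i\,\nu(\mathcal A)+\e.
\end{equation}
By proposition~\ref{chart}(iii), the annulus $\mathcal A$ has hyperbolic area at most $C/t_i$. So
lemma~\ref{spread} and propositions \ref{harnack} and \ref{trap}(i) give
$$t_i\,\nu(\mathcal A)\leq CA(t_i)+C\e\quad\text{and}\quad\nu(Y_{t_j})\geq cA(t_j)-C\e.$$
We insert these estimates in (\ref{flux}). For $i-i_0<j<i$, we use $A(t_j)\leq CA(t_i)$, which follows from
proposition~\ref{harnack}. We obtain
$$A(t_i)\geq c_2\sum_{j<i}A(t_j)-C(i+1)\e,$$
with a constant $c_2>0$ which does not depend on $L$. By induction on the partial sums,
$$A(t_I)\geq c_2(1+c_2)^{I-1}A(t_0)-C(L)\e.$$
Finally, $t_0\asymp\ell_n$ and $t_I\asymp\ell_m$. So by (\ref{qs}) and propositions \ref{chart}(iii) and
\ref{harnack}, we have $A(t_0)\asymp A_n$ and $A(t_I)\asymp A_m$. Thus
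$$A_{n+L}\geq c\,(1+c_2)^{L/4}A_n-C(L)\e,$$
with $c$ independent of $L$. It remains to choose $L$ such that $c\,(1+c_2)^{L/4}\geq3$.
\qedprop

\appendix

\section{Arithmetic conventions}\label{app}

We write $p_n/q_n=[a_0,\ldots,a_n]$ and $\ell_n=|q_n\a-p_n|$. The following facts are classical, for
$n\geq1$. First,
$$\ell_n=a_{n+2}\ell_{n+1}+\ell_{n+2}\quad\text{and}\quad\frac1{2q_{n+1}}<\ell_n<\frac1{q_{n+1}}.$$
Second, $q_{n+1}$ consecutive points of an orbit of the rotation by $\a$ cut the circle into arcs of length
$\ell_n$ or $\ell_n+\ell_{n+1}$. Third, let $h$ be any circle homeomorphism with rotation number $\a$, and let
$I$ be the short arc from a point $x$ to $h^{q_n}(x)$, that is, the one corresponding to an arc of length
$\ell_n$ for the rotation. Then $q_{n+1}$ consecutive iterates of $I$ have disjoint interiors, and
$2q_{n+1}$ consecutive iterates cover the circle.

\begin{lemma}\label{spacing}
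Assume that $[n,m]$ is tame and $2\ell_m\leq t\leq\ell_n$. Then $k$ consecutive points of an orbit of the
rotation are $t$-separated if $k\leq1/(2(M+1)t)$, and $t$-dense if $k\geq2(M+1)/t$.
\end{lemma}

\proof
For $n\leq i<m$, we have $\ell_i\leq(M+1)\ell_{i+1}$. If $\ell_{i+1}\leq t\leq\ell_i$, then $q_{i+1}$ points are
$t$-separated, and $q_{i+1}>1/(2(M+1)t)$. If $\ell_{i+1}\leq t/2\leq\ell_i$, then $q_{i+2}$ points are $t$-dense,
and $q_{i+2}<2(M+1)/t$.
\qedlem

\begin{thebibliography}{McM}

\bibitem[A]{a} {\sc L.V. Ahlfors}, {\em Lectures on quasiconformal mappings}, Van Nostrand (1966).

\bibitem[AL]{al} {\sc A. Avila \& M. Lyubich}, {\em Lebesgue measure of Feigenbaum Julia sets}, Ann. of
Math. 195 (2022).

\bibitem[Br]{br} {\sc A.D. Brjuno}, {\em Analytic form of differential equations}, Trans. Moscow Math. Soc.
25 (1971).

\bibitem[BC1]{bc1} {\sc X. Buff \& A. Ch\'eritat}, {\em On the size of quadratic Siegel disks: Part I},
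arXiv:math/0305080; published as {\em Upper bound for the size of quadratic Siegel disks}, Invent. Math. 156
(2004).

\bibitem[BC2]{bc2} {\sc X. Buff \& A. Ch\'eritat}, {\em Quadratic Julia sets with positive area}, Ann. of
Math. 176 (2012).

\bibitem[BCR]{bcr} {\sc X. Buff, A. Ch\'eritat \& P. Roesch}, {\em Biggest bounded type Siegel disks of monic
polynomials include those that stick to all critical points}, arXiv:2606.24833.

\bibitem[DH]{dh} {\sc A. Douady \& J.H. Hubbard}, {\em On the dynamics of polynomial-like mappings}, Ann.
Sci. \'Ec. Norm. Sup. 18 (1985).

\bibitem[DLZ]{dlz} {\sc D. Dudko, Y. Luo \& R. Zhang}, {\em Multicritical pseudo-Siegel bounds and the
optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

\bibitem[DL1]{dl1} {\sc D. Dudko \& M. Lyubich}, {\em Local connectivity of the Mandelbrot set at some
satellite parameters of bounded type}, Geom. Funct. Anal. 33 (2023).

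\bibitem[DL2]{dl2} {\sc D. Dudko \& M. Lyubich}, {\em Uniform a priori bounds for neutral renormalization},
arXiv:2210.09280.

\bibitem[EF]{ef} {\sc G. Estevez \& E. de Faria}, {\em Real bounds and quasisymmetric rigidity of
multicritical circle maps}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem[FM]{fm} {\sc E. de Faria \& W. de Melo}, {\em Rigidity of critical circle mappings II}, J. Amer.
Math. Soc. 13 (2000).

\bibitem[G]{g} {\sc L. Geyer}, {\em Brjuno optimality and small cycles for rational maps and meromorphic
functions of finite type}, arXiv:2612.29380.

\bibitem[Hei]{hei} {\sc J. Heinonen}, {\em Lectures on analysis on metric spaces}, Springer (2001).

\bibitem[Her]{her} {\sc M.R. Herman}, {\em Conjugaison quasi sym\'etrique des hom\'eomorphismes analytiques du
cercle \`a des rotations}, manuscript (1987).

\bibitem[McM]{mcm} {\sc C.T. McMullen}, {\em Self-similarity of Siegel disks and Hausdorff dimension of Julia
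sets}, Acta Math. 180 (1998).

\bibitem[PM]{pm} {\sc R. P\'erez-Marco}, {\em Fixed points and circle maps}, Acta Math. 179 (1997).

\bibitem[QQ]{qq} {\sc J. Qiao \& H. Qu}, {\em Arithmetic conditions for Julia sets to have positive area},
arXiv:2608.24316.

\bibitem[Sw]{sw} {\sc G. \'Swi\c atek}, {\em Rational rotation numbers for maps of the circle}, Comm. Math.
Phys. 119 (1988).

\bibitem[Y]{y} {\sc J.C. Yoccoz}, {\em Petits diviseurs en dimension 1}, Ast\'erisque 231 (1995).

\bibitem[Z]{z} {\sc G. Zhang}, {\em All bounded type Siegel disks of rational maps are quasi-disks}, Invent.
Math. 185 (2011).

\end{thebibliography}

\end{document}
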